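\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,url,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tw}{\operatorname{tw}}

\begin{document}
\title{A characterization of ball and cube packing graphs\\ in bounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the graph classes that can be represented by packings of fat objects in bounded dimension.
Define the $\ell^p$-treewidth of a graph by taking the description of treewidth in terms of balanced separators,
allowing the separators to be fractional, and measuring them in the $\ell^p$ norm.
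We prove that a class has bounded $\ell^p$-treewidth for some $p$ if and only if its members are touching graphs of cubes
in bounded dimension, and if and only if they are subgraphs of intersection graphs of balls of bounded ply in bounded dimension.
For classes of bounded degree, this is also equivalent to being touching graphs of balls in bounded dimension.
In particular, all proper minor-closed classes consist of touching graphs of cubes in bounded dimension.
\end{abstract}

A \emph{packing} is a system of compact convex sets in $\RR^n$ with non-empty and pairwise-disjoint interiors, and the intersection
graph of a packing is called a \emph{touching graph}. By the theorem of Koebe~\cite{koebe}, the touching graphs of disks in $\RR^2$
are exactly the planar graphs. In higher dimensions, several necessary conditions for the existence of a packing of balls are known:
\begin{itemize}
\item Miller, Teng, Thurston and Vavasis~\cite{mttv} proved that the graph must have strongly sublinear separators.
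This remains true for systems of balls of bounded \emph{ply}, the maximum number of sets containing a common point.
\item Benjamini and Schramm~\cite{bs} found obstructions coming from non-linear potential theory; see also~\cite{bc,lee}.
\item Dvo\v{r}\'ak and Norin~\cite{dn} bounded the asymptotic dimension of intersection graphs of balls, and more generally of space-filling systems,
in $\RR^n$ by $2n+1$. Liu and Norin~\cite{ln} improved the bound to $n+1$.
\end{itemize}
Small separators and small asymptotic dimension are not sufficient, even together. The product of the cubic tree with $\mathbb{Z}$ has both,
but it is not a touching graph of balls in any dimension~\cite{bs}.

Representations have been constructed for particular classes, each time by a different method. Graphs of polynomial growth are subgraphs
of touching graphs of unit cubes~\cite{kl}, and hyperbolic graphs of bounded degree embed quasi-isometrically in real hyperbolic spaces~\cite{bonk}.
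Dvo\v{r}\'ak et al.~\cite{boxes} represented each proper minor-closed class by touching comparable boxes in bounded dimension;
these boxes may have arbitrarily large aspect ratio.

We give a condition that is both necessary and sufficient. Graphs are finite unless stated otherwise.
For a graph $G$ and a function $\rho:V(G)\to[0,\infty)$, let $d_\rho(u,v)$ be the minimum of $\sum_{x\in V(P)}\rho(x)$ over all paths $P$ from $u$ to $v$
(or $\infty$ if there is no such path), and let $B_\rho(v,r)=\{u:d_\rho(u,v)<r\}$. Note that $d_\rho$ satisfies the triangle inequality,
although $d_\rho(v,v)=\rho(v)$. For a real number $p\ge 1$, the \emph{$\ell^p$-treewidth} $\tw_p(G)$ is the smallest $K$ such that for every probability measure
$\mu$ on $V(G)$, some function $\rho$ satisfies
$$\sum_{v\in V(G)}\rho(v)^p\le K\qquad\text{and}\qquad \mu(B_\rho(v,1))\le\tfrac12\quad\text{for all $v\in V(G)$.}$$
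If $\rho$ takes only the values $0$ and $1$, the second condition says that its support is a balanced separator.
Hence, $\tw_p(G)$ exceeds the treewidth of $G$ by at most one. Moreover, $\tw_p(G)$ does not increase when we increase $p$ or pass to a subgraph.
Weights of this kind underlie the potential-theoretic obstructions mentioned above, as well as the eigenvalue bounds of Biswal, Lee and Rao~\cite{blr}.
We show that they also suffice to construct packings.

Following~\cite{dn}, a system of bounded subsets of $\RR^n$ is \emph{$f$-space-filling} if for all $r,s>0$, no ball of radius $r$ meets more than $f(r/s)$
pairwise-disjoint members of diameter at least $s$. For example, convex sets of bounded aspect ratio have this property.

\begin{thm}\label{thm-main}
For every class $\GG$ of graphs, the following are equivalent.
\begin{itemize}
\item[(a)] For some $p\ge1$, the class $\GG$ has bounded $\ell^p$-treewidth.
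\item[(b)] For some $n$, every graph in $\GG$ is a touching graph of axis-aligned cubes in $\RR^n$.
\item[(c)] For some $n$ and $k$, every graph in $\GG$ is a subgraph of the intersection graph of a system of balls in $\RR^n$ of ply at most $k$.
\item[(d)] For some $n$, $k$ and $f$, every graph in $\GG$ is a subgraph of a $K_k$-free intersection graph of an $f$-space-filling system in $\RR^n$.
\end{itemize}
If $\GG$ has bounded maximum degree, they are also equivalent to the following.
\begin{itemize}
\item[(e)] For some $n$, every graph in $\GG$ is a touching graph of balls in $\RR^n$.
\end{itemize}
\end{thm}

Condition (a) can be verified without any geometric information. A flow argument in the style of~\cite{blr} shows that forbidding a minor
bounds the $\ell^2$-treewidth, and we obtain the following analogue of Koebe's theorem. The proof does not use the graph minor structure theorem.

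\begin{cor}\label{cor-minor}
Let $H$ be a graph and let $\Delta$ be a positive integer.
\begin{itemize}
\item[(a)] There exists $n$, depending only on $H$, such that every $H$-minor-free graph is a touching graph of axis-aligned cubes in $\RR^n$.
\item[(b)] There exists $n$ such that every graph of maximum degree at most $\Delta$ that does not contain $H$ as an induced minor is a touching graph of balls in $\RR^n$.
\end{itemize}
\end{cor}

Part (a) strengthens the theorem of~\cite{boxes} from comparable boxes to cubes. Davies et al.~\cite[Problem 23]{dghm} asked whether graphs with a forbidden
induced minor are intersection graphs of spheres in bounded dimension; part (b) gives a positive answer for graphs of bounded degree.

The core of Theorem~\ref{thm-main} is a more precise result, which ties the exponent $p$ to the dimension.
A \emph{representation of $G$ of density $M$} in $\RR^n$ consists of non-empty sets $S_v\subseteq\RR^n$ and positive numbers $r_v\ge\diam(S_v)$ for $v\in V(G)$ such that
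\begin{itemize}
\item distinct vertices $u$ and $v$ are adjacent if and only if $S_u\cap S_v\neq\emptyset$, and
\item for every $s>0$, each ball of radius $s$ meets $S_v$ for at most $M$ vertices $v$ with $r_v\ge s$.
\end{itemize}
This is a minor variation on the low-density graphs of Har-Peled and Quanrud~\cite{hq}. Covering a ball by smaller ones, we see that
\begin{equation}\label{eq-count}
\text{a ball of radius $r$ meets $S_v$ for at most $M(1+2r/s)^n$ vertices $v$ with $r_v\ge s$.}
\end{equation}
In particular, the system is $f$-space-filling for a function $f$ depending only on $M$ and $n$.

\begin{thm}\label{thm-dens}
Let $\GG$ be a class of graphs, let $n$ be a positive integer and let $p\ge1$.
\begin{itemize}
\item[(a)] If $p<n$ and $\GG$ has bounded $\ell^p$-treewidth, then the graphs in $\GG$ have representations of bounded density in $\RR^n$.
\item[(b)] If $p>n$ and the graphs in $\GG$ have representations of bounded density in $\RR^n$, then $\GG$ has bounded $\ell^p$-treewidth.
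\end{itemize}
\end{thm}

Thus, if $p_0$ is the infimum of the exponents $p$ for which $\GG$ has bounded $\ell^p$-treewidth, then the smallest dimension in which $\GG$ has bounded density
lies between $p_0$ and $p_0+1$. It equals $\lceil p_0\rceil$ unless $p_0$ is an integer. This resembles the description of the conformal dimension of a metric space
as a critical exponent~\cite{carrasco}.

Since intersection graphs of $f$-space-filling systems in $\RR^n$ have asymptotic dimension at most $n+1$ for each $f$~\cite{ln},
we also obtain a version of the theorem of~\cite{dn} whose hypothesis is purely combinatorial.

\begin{cor}
Every class of bounded $\ell^p$-treewidth has asymptotic dimension at most $\lfloor p\rfloor+2$.
\end{cor}

We add several remarks on the scope of these results.
\begin{itemize}
\item The bound on the degree in Theorem~\ref{thm-main}(e) cannot be omitted. A ball meeting three disjoint balls of radius at least $1$
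has radius at least $2/\sqrt3-1$. By a volume argument, the graph $K_{3,t}$ is therefore not an intersection graph of balls in $\RR^n$ when $t$ is large compared to $n$,
although its treewidth is at most three.
\item Complete graphs show that the dimension in (b) and (e) must depend on the value of $\tw_p$ and not only on $p$. On the other hand,
for classes of bounded degree we obtain (c) with $n=\lfloor p\rfloor+2$; see Lemmas~\ref{lem-repr} and~\ref{lem-hyp}.
For example, the graphs from Corollary~\ref{cor-minor}(b) are subgraphs of intersection graphs of balls of bounded ply in $\RR^4$.
\item The packings that we construct for (e) consist of congruent balls in a hyperbolic space, with a uniform gap between the balls that do not touch.
Such packings pass to limits. Hence, an infinite connected graph of bounded degree, such as a Cayley graph, is a touching graph of balls in some $\RR^n$
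if and only if its finite subgraphs have bounded $\ell^p$-treewidth for some $p$.
\item Large $\ell^p$-treewidth is certified by a multicommodity flow whose congestion is small in the dual norm (Lemma~\ref{lem-dual}).
These flows are therefore the only obstructions to the representations from Theorem~\ref{thm-main}.
\item We do not know whether Theorem~\ref{thm-dens}(a) holds for $p=n$. In particular, it gives representations of bounded density in $\RR^3$ for all
proper minor-closed classes, and we leave open whether $\RR^2$ suffices.
\end{itemize}

In Section~\ref{sec-part}, we turn fractional separators into partitions with small parts. In Section~\ref{sec-dens}, we use these partitions to draw the graph
one scale at a time, proving Theorem~\ref{thm-dens}. In Section~\ref{sec-balls}, we replace the arbitrary sets of a representation of bounded density by balls and cubes.
Section~\ref{sec-rout} deals with flows and minors, and the pieces are put together in Section~\ref{sec-wrapup}.

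\section{Weights and partitions}\label{sec-part}

We first observe that the constant $1/2$ in the definition of $\ell^p$-treewidth can be made arbitrarily small.

\begin{lem}\label{lem-shatter}
For all $p\ge1$ and $K,\gamma>0$, there exists $K_1$ with the following property. If $\tw_p(G)\le K$ and $\mu$ is a probability measure on $V(G)$,
then some $\rho:V(G)\to(0,1]$ satisfies $\sum_v\rho(v)^p\le K_1$ and $\mu(B_\rho(v,1))\le\gamma$ for all $v$.
\end{lem}
\begin{proof}
Suppose that $\rho\ge0$ satisfies $\mu(B_\rho(v,1))\le\beta$ for all $v$. Let $T$ be a maximal set of vertices such that the sets $B_\rho(x,1/4)$ for $x\in T$
are pairwise-disjoint and have measure greater than $\beta/2$. Then $|T|\le2/\beta$. For $x\in T$, let $\rho_x$ be given by the definition of $\tw_p(G)$ for the
normalized restriction of $\mu$ to $B_\rho(x,1)$. Let $\rho'$ be the pointwise maximum of $4\rho$ and the functions $\rho_x$, so that
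$\sum_v\rho'(v)^p\le4^p\sum_v\rho(v)^p+2K/\beta$.

We claim that $\mu(B_{\rho'}(v,1))\le\beta/2$ for every $v$. We have $B_{\rho'}(v,1)\subseteq B_\rho(v,1/4)$, and thus we can assume that the latter set has measure
greater than $\beta/2$. It then meets $B_\rho(x,1/4)$ for some $x\in T$, and so it is contained in $B_\rho(x,1)$.
Hence $B_{\rho'}(v,1)\subseteq B_{\rho_x}(v,1)\cap B_\rho(x,1)$, and the claim follows.

Start with $\rho=0$ and $\beta=1$, and repeat this step until $\beta\le\gamma$. Finally, decrease all values greater than $1$ to $1$, and increase the zero values slightly.
This does not enlarge any of the sets $B_\rho(v,1)$.
\end{proof}

For a graph $G$, let $X=V(G)\cup E(G)$, and for a vertex $v$, let $X_v\subseteq X$ consist of $v$ and the edges incident with $v$.
Then $G$ is the intersection graph of the sets $X_v$, and our representation will be the image of this system under a map from $X$ to $\RR^n$.

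The next lemma splits most of a given measure into small parts and interpolates between the parts at bounded cost. We use the random partition of
Calinescu, Karloff and Rabani~\cite{ckr}, analyzed as in~\cite{mn}. It loses a logarithmic factor, which we absorb by increasing the exponent.

\begin{lem}\label{lem-part}
For all $q>p\ge1$ and $K,\gamma>0$, there exists $K'$ with the following property. Let $G$ be a graph with vertex set $V$ and $\tw_p(G)\le K$, and let $\mu$ be a measure on $V$
giving measure at most $1$ to each vertex. Then there exist pairwise-disjoint sets $V_1,\ldots,V_N\subseteq V$ and a map $\varphi$ from $X$ to the unit ball of $(\RR^N,\|\cdot\|_1)$ such that
\begin{itemize}
\item[(i)] $\mu(V_i)\le\gamma\mu(V)$ for all $i$, and $\mu(V\setminus\bigcup_iV_i)\le\gamma\mu(V)+K'$;
\item[(ii)] if $v\in V_i$, then $\varphi$ maps all of $X_v$ to the $i$-th unit vector; and
\item[(iii)] the $\ell^1$-diameters $\sigma(v)$ of the sets $\varphi(X_v)$ satisfy $\sum_v\sigma(v)^q\le K'$.
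\end{itemize}
\end{lem}
\begin{proof}
We can assume $\mu(V)>0$. Let $\rho$ and $K_1$ be given by Lemma~\ref{lem-shatter} for $\mu/\mu(V)$. Let $\alpha=p/q<1$ and $\tau=\rho^\alpha$, and let $\nu$ be the measure
with $\nu(\{v\})=\rho(v)^p$. Choose $\eta\in(0,1/4]$, depending only on $p$, $q$, $K_1$ and $\gamma$, so that
$$8\eta\, m^{1-\alpha}\ln(K_1/m^p)\le\gamma\qquad\text{for all $m\in(0,1]$.}$$
Pick $R\in[1/2,3/4]$ uniformly at random, and independently pick an infinite sequence of independent vertices with distribution $\nu/\nu(V)$.
For $x\in V$, let $P_x$ be the set of vertices $u$ such that $x$ is the first term of the sequence lying in $B_\rho(u,R)$.
The sets $P_x$ are pairwise-disjoint, and $\mu(P_x)\le\gamma\mu(V)$ since $P_x\subseteq B_\rho(x,1)$.

Call a vertex $v$ \emph{light} if $\tau(v)<\eta/4$. Let $V_x$ be the set of light vertices $v$ such that $B_\tau(v,\eta)\subseteq P_x$; in particular, $V_x\subseteq P_x$.
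Consider a light vertex $v$. Let $m$ be the maximum of $\rho$ on $B_\tau(v,\eta)$, and let $\delta=\eta m^{1-\alpha}\le1/4$.
A path from $v$ of $\tau$-length less than $\eta$ stays in $B_\tau(v,\eta)$, where $\rho\le m^{1-\alpha}\tau$. Hence $B_\tau(v,\eta)\subseteq B_\rho(v,\delta)$,
and consequently $\nu(B_\rho(v,1/4))\ge m^p$. If the first term $x$ of the sequence lying in $B_\rho(v,R+\delta)$ belongs to $B_\rho(v,R-\delta)$, then $v\in V_x$
by the triangle inequality. Let $h(r)=\ln\nu(B_\rho(v,r))$. Since $1-e^{-t}\le t$, the probability that $v$ belongs to none of the sets $V_x$ is at most
$$4\int_{1/2}^{3/4}\bigl(h(R+\delta)-h(R-\delta)\bigr)\,dR\le8\delta\bigl(h(1)-h(1/4)\bigr)\le8\delta\ln(K_1/m^p)\le\gamma.$$
Fix an outcome in which the light vertices outside of $\bigcup_xV_x$ have measure at most $\gamma\mu(V)$, and let $V_1,\ldots,V_N$ be the non-empty sets $V_x$.
Let $K'=(8/\eta)^qK_1$. Since $\sum_v\tau(v)^q\le K_1$, at most $K'$ vertices are not light. This proves (i).

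Let $D$ be the largest pseudometric on $X$ (with infinite distances allowed) in which each set $X_v$ has diameter at most $\tau(v)$.
For $a\in X_u$ and $b\in X_v$, we have $d_\tau(u,v)\le\tau(u)+D(a,b)+\tau(v)$. If $u\in V_i$ and $v\in V_j$ with $i\ne j$, then $d_\tau(u,v)\ge\eta$.
Hence, the sets $A_i=\bigcup_{v\in V_i}X_v$ are at pairwise $D$-distance at least $\eta/2$. Define
$\varphi_i(a)=\max(0,1-4D(a,A_i)/\eta)$ and $\varphi=(\varphi_1,\ldots,\varphi_N)$. Then (ii) holds, and at most one coordinate of $\varphi$ is non-zero at each point.
It follows that $\sigma(v)\le8\tau(v)/\eta$, which gives (iii).
\end{proof}

\section{Representations of bounded density}\label{sec-dens}

Fix an integer $n$ and real numbers $p\ge1$ and $q$ such that $\max(p,n-1)<q<n$. In Lemmas~\ref{lem-flat}--\ref{lem-repr}, distances in $\RR^n$ are measured in the maximum norm
unless stated otherwise, and the constants hidden in the $O$-notation depend only on $n$ and $q$.

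An \emph{$s$-cell} is a cube $s(z+[0,1]^n)$ with $z\in\mathbb{Z}^n$. The \emph{neighbors} of an $s$-cell are the $3^n$ $s$-cells that meet it, including the cell itself.
An \emph{$s$-drawing} of $G$ is a pair $(\xi,w)$ of functions $\xi:X\to\RR^n$ and $w:V(G)\to(0,1]$ such that
$$\diam(\xi(X_v))\le w(v)s\qquad\text{whenever $w(v)<1$.}$$
The vertices with $w(v)<1$ are \emph{small}. The other vertices are \emph{large}, and their diameter is not restricted.
A vertex $v$ \emph{visits} a set if $\xi(X_v)$ meets it. The \emph{load} of the drawing is the maximum, over all $s$-cells $Q$, of the sum of $w(v)^q$ over the vertices visiting $Q$.
The drawing is \emph{flat} if no point of $\xi(X)$ lies in the interior of an $s$-cell.

We are going to decrease $s$ repeatedly while keeping the load bounded, until all vertices become large. The scheme imitates the construction of
tree decompositions from balanced separators~\cite{rs}, with the load playing the role of the size of a bag. Passing from $s$ to $\eps s$ multiplies the terms $w(v)^q$ by about $\eps^{-q}$,
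but it also provides $\eps^{-n}$ times as many cells among which they can be distributed. Flatness ensures that a large vertex visits only a small fraction of the new cells.
We obtain it by the projection argument of Federer and Fleming~\cite{ff}.

\begin{lem}\label{lem-flat}
There exists $C_0$, depending only on $n$ and $q$, such that for every $s$-drawing $(\xi,w)$ of load at most $L$, there is a flat $s$-drawing $(\xi',w')$ of load at most $C_0L$
with $|\xi'-\xi|\le s$ and $w'\ge w$.
\end{lem}
\begin{proof}
We can assume $s=1$. For each small vertex $v$, fix a point $x_v\in\xi(X_v)$ and a cell $Q_v$ containing it. Since $q<n$, the function $|x|^{-q}$ is locally integrable.
By averaging, each cell $Q$ contains a point $o_Q\notin\xi(X)$ at distance at least $1/4$ from its boundary such that
\begin{equation}\label{eq-center}
\sum_{v:\,Q_v=Q}\frac{w(v)^q}{|x_v-o_Q|^q}=O(L).
\end{equation}
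Let $\pi$ be the map that projects each set $Q\setminus\{o_Q\}$ from $o_Q$ onto the boundary of $Q$. We claim that for $x\in Q$ and for any $y$ in the domain of $\pi$,
$$|\pi(x)-\pi(y)|=O\bigl(|x-y|/|x-o_Q|\bigr).$$
If $y\in Q$, then the unit vectors in the directions $x-o_Q$ and $y-o_Q$ differ by at most $2|x-y|/|x-o_Q|$, and the point where a ray from $o_Q$ leaves $Q$
is an $O(1)$-Lipschitz function of its direction. Otherwise, $y$ lies in another cell $Q'$, and the segment $xy$ contains a point $x'$ of the boundary of $Q$ and a point $y'$
of the boundary of $Q'$. These points are fixed by $\pi$. The previous case, with $x'$ and $y'$ in the role of $x$, shows that $|x'-\pi(x)|$ and $|y'-\pi(y)|$ are $O(|x-y|)$.
The claim follows, since $|x-o_Q|\le1$.

Let $\xi'=\pi\circ\xi$. Let $w'(v)=1$ for large $v$, and $w'(v)=\min(1,Cw(v)/|x_v-o_{Q_v}|)$ for small $v$. For a suitable constant $C\ge1$, the claim shows that $(\xi',w')$ is a flat $1$-drawing.
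If $\xi'(X_v)$ meets a cell $Q$, then $\xi(X_v)$ meets a neighbor of $Q$. This holds for at most $3^nL$ vertices with $w(v)=1$.
If it holds for a vertex with $w(v)<1$, then $Q_v$ is at distance at most $2$ from $Q$. By (\ref{eq-center}), the load is $O(L)$.
\end{proof}

The following lemma is the main step. Random choices at successive scales were also used by Krauthgamer and Lee~\cite{kl} to embed graphs of polynomial growth.
Like them, we need the Lov\'asz Local Lemma~\cite{as}: if each of finitely many events has probability at most $1/(4D)$ and is mutually independent of all but at most $D\ge1$ of the others,
then with positive probability none of them occurs.

\begin{lem}\label{lem-spread}
For all $K,\theta>0$, there exist $\eps\in(0,1/2]$ and $L_0\ge1$ with the following property. Suppose that $\tw_p(G)\le K$ and $L\ge L_0$, and let $(\xi,w)$ be a flat $s$-drawing
of $G$ of load at most $L$. Then $G$ has an $\eps s$-drawing $(\xi',w')$ of load at most $\theta L$ with $|\xi'-\xi|\le3^ns$ and $w'\ge\min(1,2w)$.
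\end{lem}
\begin{proof}
We can assume $s=1$. We will choose $\eps$ small, then $\gamma>0$ small, and then $L_0$ large. Let $K'$ be given by Lemma~\ref{lem-part} for $q$, $p$, $K$ and $\gamma$.
The words small, large and visit refer to $(\xi,w)$, and a cell means a $1$-cell.

For a cell $Q$, let $\mu_Q$ give measure $w(v)^q$ to each vertex $v$ visiting a neighbor of $Q$, and measure zero to all other vertices. Its total measure is at most $3^nL$.
Let $V_{Q,i}$, $\varphi_Q=(\varphi_{Q,i})_i$ and $\sigma_Q$ be obtained by applying Lemma~\ref{lem-part} to $\mu_Q$. Let $\chi_Q(y)=\max(0,1-\dist(y,Q))$. Note that on $Q$,
we have $\chi_Q=1$, and $\chi_{Q'}=0$ unless $Q'$ is a neighbor of $Q$. Choose vectors $t_{Q,i}\in[0,1]^n$ independently and uniformly at random, and define
$$\xi'(a)=\xi(a)+\sum_Q\chi_Q(\xi(a))\sum_i\varphi_{Q,i}(a)\,t_{Q,i}.$$
Clearly $|\xi'-\xi|\le3^n$. For a small vertex $v$, at most $4^n$ cells $Q$ are at distance less than $1$ from $\xi(X_v)$; let $\sigma(v)$ be the sum of $\sigma_Q(v)$ over these cells.
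Since the functions $\chi_Q$ are $1$-Lipschitz, we have $\diam(\xi'(X_v))\le5^nw(v)+\sigma(v)$. For a large vertex $v$, let $\sigma(v)=0$. Setting
$$w'(v)=\min\bigl(1,(5^nw(v)+\sigma(v))/\eps\bigr),$$
we obtain an $\eps$-drawing with $w'\ge\min(1,2w)$. It remains to bound its load.

Consider a cell $Q$ and an $\eps$-cell $U$. Let $W_{Q,U}$ be the set of vertices $v$ such that some $a\in X_v$ satisfies $\xi(a)\in Q$ and $\xi'(a)\in U$.
This set is empty unless $\dist(Q,U)\le3^n$. Say that a vertex visiting $Q$ is \emph{$Q$-good} if it belongs to $\bigcup_iV_{Q',i}$ for every neighbor $Q'$ of $Q$.
Let $\hat w(v)=\min(1,w(v)/\eps)$, and let $Z_{Q,U}$ be the sum of $\hat w(v)^q$ over the $Q$-good vertices of $W_{Q,U}$.

We have $w'\le5^n\hat w+\sigma/\eps$. By Lemma~\ref{lem-part}(iii), the sum of $\sigma(v)^q$ over the vertices visiting $Q$ is $O(K')$, since only the cells at distance at most $2$ from $Q$ contribute.
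By Lemma~\ref{lem-part}(i), the sum of $w(v)^q$ over the vertices that visit $Q$ and are not $Q$-good is $O(\gamma L+K')$. Therefore,
\begin{equation}\label{eq-load}
\sum_{v\in W_{Q,U}}w'(v)^q=O\bigl(Z_{Q,U}+\eps^{-q}(\gamma L+K')\bigr).
\end{equation}

To estimate $Z_{Q,U}$, let us condition on all vectors $t_{Q',i}$ with $Q'\ne Q$. Let $v\in V_{Q,i}$ be $Q$-good. By Lemma~\ref{lem-part}(ii), the map $\varphi_{Q'}$ is constant on $X_v$
for each neighbor $Q'$ of $Q$. Hence, there is a $3^n$-Lipschitz map $h_v:Q\to\RR^n$, determined by the conditioning, such that
$$\xi'(a)=h_v(\xi(a))+t_{Q,i}\qquad\text{for all $a\in X_v$ with $\xi(a)\in Q$.}$$
The set $\xi(X_v)\cap Q$ has diameter at most $w(v)$, even if $v$ is large, and by flatness it lies in the boundary of $Q$. Its image under $h_v$ is thus covered by
$O(\max(1,w(v)/\eps)^{n-1})$ sets of diameter at most $\eps$. The translate of such a set by $t_{Q,i}$ meets $U$ with probability $O(\eps^n)$.
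Since $n-1<q$, the expected contribution of $v$ to $Z_{Q,U}$ is
$$O\bigl(\eps^n\max(1,w(v)/\eps)^q\,\hat w(v)^q\bigr)=O\bigl(\eps^{n-q}w(v)^q\bigr).$$
Consequently, $\EE[Z_{Q,U}]\le C\eps^{n-q}L$ for a constant $C$ depending only on $n$ and $q$.
The contributions of the different parts $V_{Q,i}$ are independent, and the $i$-th one lies between $0$ and $\eps^{-q}\mu_Q(V_{Q,i})$.
By Lemma~\ref{lem-part}(i), the variance of $Z_{Q,U}$ is at most $\eps^{-2q}\gamma(3^nL)^2$. Chebyshev's inequality gives
$$\Pr\bigl[Z_{Q,U}>(C+1)\eps^{n-q}L\bigr]\le9^n\gamma\eps^{-2n},$$
and the same bound holds without the conditioning.

Let $\mathcal{E}_Q$ be the event that $Z_{Q,U}>(C+1)\eps^{n-q}L$ for some $U$. Only $O(\eps^{-n})$ choices of $U$ are relevant, and so $\Pr[\mathcal{E}_Q]=O(\gamma\eps^{-3n})$.
The event is determined by the vectors chosen for the neighbors of $Q$, and thus it is mutually independent of all but at most $5^n$ other events. Only finitely many cells are visited.
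Hence, if $\gamma\le\eps^n$ is small enough in terms of $\eps$, then by the Local Lemma we can choose the vectors so that none of the events occurs.
For each $U$, only $O(1)$ sets $W_{Q,U}$ are non-empty. By (\ref{eq-load}), the load of $(\xi',w')$ is
$$O(\eps^{n-q}L+\eps^{-q}K').$$
Since $q<n$, we can choose $\eps$ so that the first term contributes at most $\theta L/2$. The constant $K'$ does not depend on $L$,
and so we can then choose $L_0$ so that the second term also contributes at most $\theta L/2$.
\end{proof}

Iterating these two lemmas gives the representation. For graphs of bounded degree, we can additionally make the sizes of adjacent vertices comparable.

\begin{lem}\label{lem-repr}
For every $K>0$, there exists $M$ such that every graph $G$ with $\tw_p(G)\le K$ has a representation of density $M$ in $\RR^n$.
If $G$ has maximum degree at most $\Delta$ and $M$ is allowed to depend on $\Delta$, we can also ensure that $r_v\le Mr_u$ for all adjacent $u$ and $v$.
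\end{lem}
\begin{proof}
Let $b=1$ for the first claim and $b=1+3^n\Delta$ for the second one. Let $\eps$ and $L=L_0$ be given by Lemma~\ref{lem-spread} for $\theta=1/(C_0b)$.
We construct flat $\eps^j$-drawings $(\xi_j,w_j)$ of load at most $L$, starting with $\xi_0=0$ and $w_0=1/(2|V(G)|)$.

Suppose that $(\xi_j,w_j)$ is given. When proving the second claim, we first change the weight of every neighbor of a large vertex to $1$.
If a small vertex visits a cell $Q$, then all vertices adjacent to it visit neighbors of $Q$. Hence, this change increases the load by at most $3^nL\Delta$.
In both cases, we now have a flat drawing of load at most $bL$. We obtain $(\xi_{j+1},w_{j+1})$ by applying Lemma~\ref{lem-spread} and then Lemma~\ref{lem-flat}.

Since $w_{j+1}\ge\min(1,2w_j)$, for each vertex $v$ there is an index $j(v)\ge1$ such that $w_j(v)=1$ exactly when $j\ge j(v)$. In the setting of the second claim,
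$|j(u)-j(v)|\le1$ for adjacent $u$ and $v$. Let $J=\max_vj(v)$, and let $\xi:X\to\RR^n$ be an injective map with $|\xi-\xi_J|\le\eps^J$.
Then $|\xi-\xi_j|=O(\eps^j)$ for all $j\le J$, and $G$ is the intersection graph of the sets $S_v=\xi(X_v)$. As $v$ is small in the drawing with index $j(v)-1$,
the Euclidean diameter of $S_v$ is at most $r_v=C\eps^{j(v)-1}$ for a suitable constant $C=O(1)$.

Consider a ball of radius $s$. Let $W$ be the set of vertices $v$ such that $r_v\ge s$ and $S_v$ meets the ball. Suppose that $W\ne\emptyset$ and let $j=\max_{v\in W}j(v)$,
so that $s=O(\eps^{j-1})$. In the drawing $(\xi_j,w_j)$, all vertices of $W$ are large and visit a common ball of radius $O(\eps^{j-1})$.
This ball meets $O(\eps^{-n})$ of the $\eps^j$-cells, and thus $|W|=O(\eps^{-n}L)$. It suffices to take $M$ larger than this bound and than $1/\eps$.
\end{proof}

The converse is a variant of the usual proof of geometric separator theorems; compare~\cite{hq}.

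\begin{proof}[Proof of Theorem~\ref{thm-dens}]
Part (a) follows from Lemma~\ref{lem-repr}. For (b), let $p>n$, consider a representation of $G$ of density $M$ in $\RR^n$, and let $\mu$ be a probability measure on $V(G)$.
Fix points $x_v\in S_v$, and let $B(o,r)$ be a smallest closed Euclidean ball such that $\mu(\{v:x_v\in B(o,r)\})>1/2$.
If $r=0$, then at most $M$ vertices satisfy $x_v=o$, and we let $\rho$ be the indicator function of the set of these vertices.

Otherwise, let $\rho(v)=\min(1,2r_v/r)$ if $S_v$ meets $B(o,2r)$, and $\rho(v)=0$ if it does not. By (\ref{eq-count}), at most $M(1+2^{i+3})^n$ vertices satisfy $\rho(v)\ge2^{-i}$.
Since $p>n$, the sum $\sum_v\rho(v)^p$ is bounded in terms of $M$, $n$ and $p$.

Suppose that $\mu(B_\rho(v,1))>1/2$ for some $v$. Then $B_\rho(v,1)$ contains a vertex $u$ with $x_u\in B(o,r)$. Each $u'\in B_\rho(v,1)$ is joined to $u$ by a walk of total weight less than $2$
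whose vertices have weight less than $1$. By induction along the walk, the sets representing its vertices all meet $B(o,2r)$, and their diameters sum to less than $r$.
Hence $|x_{u'}-x_u|<r$ for all $u'\in B_\rho(v,1)$, which contradicts the minimality of $r$.
\end{proof}

\section{Balls and cubes}\label{sec-balls}

From now on, $|\cdot|$ is the Euclidean norm. We need the following case of Assouad's embedding theorem.

\begin{lem}[Assouad~\cite{assouad}]\label{lem-assouad}
For every $n$ and every $\alpha\in(0,1)$, there exist $m$, $\lambda\in(0,1]$ and $z:\RR^n\to\RR^m$ such that for all $x,x'\in\RR^n$,
$$\lambda|x-x'|^\alpha\le\|z(x)-z(x')\|_\infty\le|z(x)-z(x')|\le|x-x'|^\alpha.$$
\end{lem}

Replacing each set of a representation by a ball that contains it may create long chains of nested balls. To avoid this, we place the balls in additional dimensions
and deform $\RR^n$ so that each set $S_v$ lands on the boundary of its ball, while the points away from $S_v$ stay outside.

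\begin{lem}\label{lem-ply}
For all $n$ and $M$, there exist $n'$ and $M'$ such that every graph $G$ with a representation of density $M$ in $\RR^n$ is a subgraph of the intersection graph of a system of
balls in $\RR^{n'}$ of ply at most $M'$. The same is true with axis-aligned cubes in place of balls.
\end{lem}
\begin{proof}
Let $\|\cdot\|$ be the Euclidean norm for balls and the maximum norm for cubes. By scaling, we can assume $r_v\le1/4$ for all $v$.
Let $j(v)\ge1$ be the largest integer with $r_v\le4^{-j(v)}$, and fix $x_v\in S_v$. By (\ref{eq-count}), for each $t$ there is an integer $N(t)$, depending only on $t$, $n$ and $M$,
such that for all $x$ and $j$, at most $N(t)$ vertices satisfy $j(v)\le j$ and $\dist(x,S_v)\le t4^{-j}$.

Let $m$, $\lambda$ and $z$ be given by Lemma~\ref{lem-assouad} for $\alpha=1/2$. Let $z_j$ be obtained from $z$ by replacing each coordinate function $\zeta$ by
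$\zeta_j(x)=\inf_y(\zeta(y)+2^j|x-y|)$. Then $\zeta_j$ is $2^j$-Lipschitz and $\zeta-2^{-j-2}\le\zeta_j\le\zeta$. Let
$$a=N(2),\quad A=4(2a+m),\quad\eta=\frac1{8A},\quad R=\frac{8A}{\eta},\quad D=(4R/\lambda)^2.$$
Choose an integer $\ell$ with $2^\ell\ge2A(D+1)$, and let $D'=(D+2\cdot4^\ell)4^\ell$ and $k=N(D'+1)$.
Coloring greedily in the order of increasing $j(v)$, we find a coloring $c:V(G)\to\{1,\ldots,k\}$ such that $c(u)\ne c(v)$ whenever $u\ne v$ and
$\dist(S_u,S_v)\le D'4^{-\max(j(u),j(v))}$. For $j\ge j(v)$, let
$$\chi_{v,j}(x)=\min\bigl(1,\max(0,2-4^j\dist(x,S_v))\bigr),$$
and for $j<j(v)$, let $\chi_{v,j}=0$. The coloring has the following property.
\begin{itemize}
\item[($*$)] If $j\ge j(v)$, $\dist(x,S_v)\le D4^{-j}$ and $|i-j|\le\ell$, then $\chi_{u,i}(x)=0$ for all $u\ne v$ with $c(u)=c(v)$.
\end{itemize}
Indeed, otherwise $\max(j(u),j(v))\le j+\ell$ and $\dist(S_u,S_v)\le(D+2\cdot4^\ell)4^{-j}=D'4^{-j-\ell}$.

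We work in $\RR^m\times\RR^k$. Let $e_1,\ldots,e_k$ be the unit vectors of the second factor; the corresponding coordinates are denoted by superscripts.
We define maps $F_j=(z_j,y_j):\RR^n\to\RR^m\times\RR^k$, starting with $y_0=0$. In step $j\ge1$, we first assign to each vertex $v$ with $j(v)=j$
the $\|\cdot\|$-ball $B_v$ with radius $R_v=R2^{-j}$ and center
$$o_v=F_{j-1}(x_v)-(R_v+2^{1-j})e_{c(v)},$$
and we let $g_v(y)=\|y-o_v\|-R_v$. Then we set
$$y_j(x)=y_{j-1}(x)+\sum_{v:\,j(v)\le j}\chi_{v,j}(x)\bigl(2^{-j}-g_v(F_{j-1}(x))\bigr)e_{c(v)}.$$
Informally, this step moves the points near $S_v$ to distance about $2^{-j}$ from $B_v$.

Let $\Omega_v$ be the set of points at $\ell^1$-distance at most $4A2^{-j(v)}=\eta R_v/2$ from $o_v+R_ve_{c(v)}$. On this convex set, the gradient of $g_v$ differs from $e_{c(v)}$
by at most $\eta$ in each coordinate (for cubes, it equals $e_{c(v)}$). Hence
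\begin{equation}\label{eq-cap}
\bigl|g_v(y)-g_v(y')-(y-y')^{c(v)}\bigr|\le\eta\|y-y'\|_1\qquad\text{for $y,y'\in\Omega_v$.}
\end{equation}
We prove the following statements by induction on $j\ge1$. Note that (I3) also holds for $j=0$.
\begin{itemize}
\item[(I1)] If $j(v)\le j$ and $\dist(x,S_v)\le2\cdot4^{-j}$, then $2^{-j}\le g_v(F_{j-1}(x))\le3\cdot2^{-j}$.
\item[(I2)] $\|F_j(x)-F_{j-1}(x)\|_1\le A2^{-j}$ for all $x$.
\item[(I3)] $\|F_j(x)-F_j(x')\|_1\le A2^j|x-x'|$ for all $x$ and $x'$.
\end{itemize}
We first record two consequences, for a vertex $v$ of color $c$. Suppose that $\dist(x,S_v)\le2\cdot4^{-j(v)}$ and that the statements hold up to an index $i\ge j(v)-1$.
Since $|x-x_v|\le3\cdot4^{-j(v)}$, the $\ell^1$-distance from $F_i(x)$ to $o_v+R_ve_c$ is at most $(2A+\frac32A+2)2^{-j(v)}$. Thus $F_i(x)\in\Omega_v$;
this justifies all uses of (\ref{eq-cap}) below. Next, if the statements hold up to the index $j(v)-1$, then
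\begin{equation}\label{eq-quiet}
\bigl|F^c_{j(v)-1}(x)-F^c_{j(v)-1}(x_v)\bigr|\le2^{-j(v)-1}\qquad\text{whenever $\dist(x,S_v)\le D4^{-j(v)}$.}
\end{equation}
Indeed, by ($*$), the function $F^c_{j(v)-1}$ agrees at $x$ and $x_v$ with $F^c_i$, where $i=\max(0,j(v)-\ell)$. If $i=0$, then both values are zero.
Otherwise, by (I3) they differ by at most $A2^{j(v)-\ell}(D+1)4^{-j(v)}\le2^{-j(v)-1}$.

Let us now perform the induction step, starting with (I1). If $j(v)=j$, then $g_v(F_{j-1}(x_v))=2^{1-j}$. By (\ref{eq-cap}) and (\ref{eq-quiet}),
the value $g_v(F_{j-1}(x))$ differs from this by at most $(\frac12+\frac32\eta A)2^{-j}\le2^{-j}$. If $j(v)<j$, then $\chi_{v,j-1}(x)=1$. By ($*$), step $j-1$
changed the coordinate $c(v)$ at $x$ by exactly $2^{1-j}-g_v(F_{j-2}(x))$. Hence, (\ref{eq-cap}) gives $|g_v(F_{j-1}(x))-2^{1-j}|\le\eta A2^{1-j}\le2^{-j}$. This proves (I1).

At most $a$ terms of the sum defining $y_j(x)$ are non-zero, and by (I1), each has norm at most $2^{1-j}$. As $\|z_j(x)-z_{j-1}(x)\|_1\le m2^{-j}$, we obtain (I2).

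It suffices to prove (I3) for each $x$ and all $x'$ sufficiently close to $x$. For a function $h$, write $[h]=h(x')-h(x)$. Only the vertices with $j(v)\le j$ and $\dist(x,S_v)\le2\cdot4^{-j}$
contribute to the sums defining $y_j(x)$ and $y_j(x')$. There are at most $a$ of them, and they have distinct colors. For such a vertex $v$ of color $c$,
$$[F^c_j]=[F^c_{j-1}]-\chi_{v,j}(x')\,[g_v\circ F_{j-1}]+[\chi_{v,j}]\bigl(2^{-j}-g_v(F_{j-1}(x))\bigr).$$
By (\ref{eq-cap}) and (I1), we get $|[F^c_j]|\le|[F^c_{j-1}]|+\eta\|[F_{j-1}]\|_1+2^{j+1}|x-x'|$. Since $a\eta\le1/2$, summing over all coordinates gives
$$\|[F_j]\|_1\le(1+a\eta)\|[F_{j-1}]\|_1+(2a+m)2^j|x-x'|\le\bigl(\tfrac34+\tfrac14\bigr)A2^j|x-x'|.$$
This finishes the induction.

By (I2), the maps $F_j$ converge to a map $F$ whose first component is $z$, and $\|F(x)-F_j(x)\|_1\le A2^{-j}$. By (I1), we have $g_v(F(x))=0$ for $x\in S_v$.
Therefore $F(S_v)\subseteq B_v$, and the balls of adjacent vertices intersect. We claim that there is $\beta>0$, depending only on $n$ and $M$, such that
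\begin{equation}\label{eq-gap}
g_v(F(x))\ge\beta\sqrt{\dist(x,S_v)}\qquad\text{for all $v$ and $x$.}
\end{equation}
Let $\delta=\dist(x,S_v)$, $j=j(v)$ and $c=c(v)$. For $\delta=0$, the claim follows from (I1). We distinguish three further cases.
\begin{itemize}
\item If $\delta>D4^{-j}$, then $g_v(F(x))\ge\|F(x)-F(x_v)\|-2R_v\ge\lambda\sqrt\delta-2R2^{-j}\ge\lambda\sqrt\delta/2$.
\item If $2\cdot4^{-j}\le\delta\le D4^{-j}$, then by ($*$), the coordinate $c$ at $x$ does not change in the steps $j,\ldots,j+\ell$. By (\ref{eq-quiet}),
$$F^c(x)\ge F^c_{j-1}(x_v)-2^{-j-1}-A2^{-j-\ell}\ge F^c_{j-1}(x_v)-2^{-j}.$$
Hence $g_v(F(x))\ge F^c(x)-o_v^c-R_v\ge2^{-j}\ge\sqrt{\delta/D}$.
\item If $0<\delta<2\cdot4^{-j}$, let $i\ge j$ be the largest integer with $\delta<2\cdot4^{-i}$. By (\ref{eq-cap}), the value $g_v(F_i(x))$ differs by at most $\eta A2^{-i}$
from a convex combination of $2^{-i}$ and $g_v(F_{i-1}(x))$, and this combination is at least $2^{-i}$ by (I1). By ($*$), the coordinate $c$ at $x$ does not change in the steps $i+1,\ldots,i+\ell$.
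Using (\ref{eq-cap}) once more, we get
$$g_v(F(x))\ge(1-2\eta A-A2^{-\ell})2^{-i}\ge2^{-i-1}\ge\sqrt\delta/3.$$
\end{itemize}
This proves (\ref{eq-gap}).

Finally, consider a set of balls with a common point, and let $B_v$ be one of them with $j(v)$ maximum. Every ball $B_u$ of the set satisfies $g_u(F(x_v))\le2R_v$,
and so $\dist(x_v,S_u)\le(2R/\beta)^24^{-j(v)}$ by (\ref{eq-gap}). Thus the ply is at most $N((2R/\beta)^2)$.
\end{proof}

For cubes, the overlaps and the unwanted edges can be removed in additional coordinates. A similar argument is used for boxes in~\cite{boxes}.

\begin{lem}\label{lem-cubes}
For all $n$ and $M$, there exists $n'$ such that if $H$ is the intersection graph of a system of axis-aligned cubes in $\RR^n$ of ply at most $M$,
then every subgraph $G$ of $H$ is a touching graph of axis-aligned cubes in $\RR^{n'}$.
\end{lem}
\begin{proof}
We can assume $V(G)=V(H)$. Let the cube $B_v$ representing $v$ have side $2R_v$, and order the vertices by non-increasing $R_v$. By comparing volumes, the number of vertices $u$ preceding $v$
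such that $B_u$ is at $\ell^\infty$-distance at most $2R_v$ from $B_v$ is bounded in terms of $n$ and $M$. Hence, we can greedily color the vertices by a bounded number of colors so that
all such pairs $u,v$ get different colors. This is a proper coloring of $H$, and the earlier neighbors of any vertex have distinct colors.
Therefore, any two color classes induce a forest in $H$.

Let $R=\min_vR_v$. We add one coordinate for each pair of colors $c<c'$. Since the vertices of these colors induce a forest, we can assign to them numbers $h(v)\in(-R,R)$ so that
for each edge $uv$ of $H$ with $u$ of color $c$ and $v$ of color $c'$, we have $h(u)=h(v)$ if $uv\in E(G)$, and $h(u)<h(v)$ otherwise.
In the new coordinate, a vertex $v$ gets the interval $[h(v)-2R_v,h(v)]$ if it has color $c$, the interval $[h(v),h(v)+2R_v]$ if it has color $c'$, and $[-R_v,R_v]$ otherwise.

The resulting boxes are cubes, and the cubes of vertices non-adjacent in $H$ remain disjoint. Consider an edge $uv$ of $H$. The intervals of $u$ and $v$ intersect in all coordinates except possibly
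the one added for the pair of their colors. In this coordinate, they share exactly one point if $uv\in E(G)$, and they are disjoint otherwise.
\end{proof}

To obtain touching balls, we pass to the hyperbolic space $\HH^n$. Recall that in the upper half-space model, hyperbolic balls are Euclidean balls.
The last step of the following proof is a hyperbolic form of the familiar realization of a graph by unit vectors with prescribed inner products; compare~\cite{fm}.

\begin{lem}\label{lem-hyp}
For all positive integers $n$, $M$ and $\Delta$, there exist $M'$ and $n'$ with the following property. Let $G$ be a graph of maximum degree at most $\Delta$ with a representation of density $M$
in $\RR^n$ such that $r_v\le Mr_u$ for all adjacent $u$ and $v$. Then $G$ is a subgraph of the intersection graph of a system of balls in $\RR^{n+1}$ of ply at most $M'$,
and $G$ is a touching graph of balls in $\RR^{n'}$.
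\end{lem}
\begin{proof}
Fix points $x_v\in S_v$ and let $\alpha\in(0,1]$. Let $z:\RR^n\to\RR^m$ be the identity if $\alpha=1$, and the map from Lemma~\ref{lem-assouad} otherwise.
Consider the points $\psi(v)=(\alpha z(x_v),r_v^\alpha)$ of the upper half-space model of $\HH^{m+1}$, and let $d_{uv}$ be the hyperbolic distance between $\psi(u)$ and $\psi(v)$.
If $uv$ is an edge and $r_u\le r_v$, then $|x_u-x_v|\le2r_v$. Moving first vertically and then horizontally, we see that
$$d_{uv}\le\alpha(\ln M+2).$$
Conversely, if $d_{uv}\le t$, then $r_u\ge e^{-t/\alpha}r_v$ and $\alpha|z(x_u)-z(x_v)|\le e^tr_v^\alpha$, and the latter inequality bounds $|x_u-x_v|/r_v$.
By (\ref{eq-count}), for each $v$, the number of such vertices $u$ is bounded in terms of $t$, $\alpha$, $n$ and $M$.
Hence, for $\alpha=1$, the hyperbolic balls of radius $\ln M+2$ around the points $\psi(v)$ prove the first claim.

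For the second claim, let $\tau=2-\frac1{2\Delta}$. Choose $\alpha$, depending only on $M$ and $\Delta$, so small that every edge $uv$ satisfies $d_{uv}\le1$ and
$$0<\beta_{uv}:=2\cosh d_{uv}-\tau\le1/\Delta.$$
For a vertex $v$, let $\beta_v=1-\sum_{u:\,uv\in E(G)}\beta_{uv}\ge0$. Greedily choose a coloring $c$ of $X=V(G)\cup E(G)$ by a bounded number $k$ of colors so that
the elements of $X_u\cup X_v$ have distinct colors whenever $d_{uv}\le1$. Then $\nu_v=\sum_{a\in X_v}\sqrt{\beta_a}\,e_{c(a)}$ is a unit vector in $\RR^k$.
If $u\ne v$ and $d_{uv}\le1$, then $\langle\nu_u,\nu_v\rangle$ equals $\beta_{uv}$ when $uv$ is an edge, and it equals $0$ otherwise.

Now view $\psi(v)$ as a point of the hyperboloid model, with Lorentzian square $-1$. The vector $(\sqrt2\,\psi(v),\nu_v)$ also has Lorentzian square $-1$, and so it is a point of $\HH^{m+k+1}$.
The hyperbolic cosine of the distance between the points obtained from distinct vertices $u$ and $v$ is $2\cosh d_{uv}-\langle\nu_u,\nu_v\rangle$.
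This equals $\tau$ if $uv$ is an edge. Otherwise it is at least $2$; for $d_{uv}>1$, we use that $2\cosh1-1>2$.
Therefore, the balls of radius $\frac12\operatorname{arcosh}\tau$ around these points form a packing whose touching graph is $G$.
\end{proof}

\section{Routings and forbidden minors}\label{sec-rout}

This section adapts the flow method of Biswal, Lee and Rao~\cite{blr}, which was applied to induced minors by Korhonen and Lokshtanov~\cite{korlok}.
We include the short proofs, since we need arbitrary measures and do not need good constants.

A \emph{routing} in $G$ consists of a probability measure $\mu$ on $V(G)$ and, for each ordered pair $(u,v)$ of vertices, a random subgraph $P_{u,v}$ that is either empty or a path from $u$ to $v$.
Let $P=P_{u,v}$, where $u$ and $v$ are chosen independently according to $\mu$. The \emph{value} of the routing is $\Pr[P\ne\emptyset]$, and its \emph{congestion} is the function
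$\kappa(x)=\Pr[x\in V(P)]$.

\begin{lem}\label{lem-dual}
Let $p>1$ and $p^*=p/(p-1)$. A class $\GG$ has unbounded $\ell^p$-treewidth if and only if for every $\delta>0$, some graph in $\GG$ has a routing of value greater than $1/8$
whose congestion satisfies $\|\kappa\|_{p^*}<\delta$.
\end{lem}
\begin{proof}
Suppose that a measure $\mu$ shows that $\tw_p(G)>(4/\delta)^p$. For every $\rho\ge0$ with $\|\rho\|_p\le1/\delta$, some set $B_\rho(x,1/4)=B_{4\rho}(x,1)$ has measure greater than $1/2$.
Hence $\Pr[d_\rho(u,v)<1/2]>1/4$, and $\EE[\min(1,d_\rho(u,v))]<7/8$. This expectation is the minimum of
$$\Pr[P=\emptyset]+\sum_x\rho(x)\kappa(x)$$
over all routings with the measure $\mu$. The expression is affine both in $\rho$ and in the distributions of the subgraphs $P_{u,v}$, and these range over compact convex sets.
By the minimax theorem, a single routing makes it less than $7/8$ for all $\rho$. That is, $\Pr[P=\emptyset]+\|\kappa\|_{p^*}/\delta<7/8$, as required.

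Conversely, suppose that $\tw_p(G)\le K$, and consider a routing of value greater than $1/8$. Let $\rho$ and $K_1$ be given by Lemma~\ref{lem-shatter} for its measure and $\gamma=1/16$.
With probability at least $1/16$, the subgraph $P$ is a path of weight at least $1$. Therefore $1/16\le\sum_x\rho(x)\kappa(x)\le K_1^{1/p}\|\kappa\|_{p^*}$.
\end{proof}

\begin{lem}\label{lem-minor}
For every graph $H$, the class of $H$-minor-free graphs has bounded $\ell^2$-treewidth. For every $\Delta$, so does the class of graphs of maximum degree at most $\Delta$
that do not contain $H$ as an induced minor.
\end{lem}
\begin{proof}
By adding a universal vertex, we can assume that $H$ has no isolated vertices. Let $J$ be obtained from $H$ by replacing each edge by a path of length four.
Then $J$ is a subgraph of $K_{s,s}$ for some $s$. For the first claim, say that two subgraphs \emph{collide} if they share a vertex, and let $b=1$.
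For the second claim, say that they collide if they share a vertex or are joined by an edge, and let $b=\Delta+1$.

Suppose that the claim fails. By Lemma~\ref{lem-dual}, some graph $G$ of the class has a routing of value greater than $1/8$ such that $s^4b\|\kappa\|_2^2<8^{-s^2}$.
Map the vertices of $K_{s,s}$ to independent $\mu$-random vertices $u_1,\ldots,u_s,v_1,\ldots,v_s$ of $G$. Then, for each edge of $K_{s,s}$, independently sample the corresponding subgraph $P_{u_i,v_j}$.
By two applications of Jensen's inequality, all $s^2$ subgraphs are non-empty with probability at least $8^{-s^2}$. The subgraphs assigned to two disjoint edges of $K_{s,s}$ are independent copies of $P$,
and so they collide with probability at most $b\|\kappa\|_2^2$. Hence, there is an outcome in which all edges of $J$ are assigned paths, and the paths assigned to disjoint edges do not collide.

For $x\in V(H)$, let $A_x$ be the union of the paths assigned to the edges of $J$ incident with $x$. For $xy\in E(H)$, let $C_{xy}$ be the union of the paths assigned to the two middle edges of the path
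replacing $xy$. These subgraphs are connected, $C_{xy}$ meets $A_x$ and $A_y$, and no other two of them collide. For each edge $xy$, take a shortest path from $A_x$ to $A_y$ in $C_{xy}$,
and add its internal vertices to one of $A_x$ and $A_y$. The resulting sets are the branch sets of $H$ as a minor of $G$, and as an induced minor in the setting of the second claim. This is a contradiction.
\end{proof}

\section{The characterization}\label{sec-wrapup}

It remains to combine the lemmas.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Suppose that (a) holds. By Lemma~\ref{lem-repr}, there exist $n$ and $M$ such that every graph in $\GG$ has a representation of density $M$ in $\RR^n$.
Lemma~\ref{lem-ply} gives (c), and together with Lemma~\ref{lem-cubes} it gives (b). The representations are space-filling by (\ref{eq-count}).
Moreover, if $v$ is the vertex of a clique with $r_v$ minimum, then all sets of the clique meet a ball of radius $r_v$ containing $S_v$. Hence, cliques have size at most $M$, and (d) holds.
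If $\GG$ has bounded maximum degree, then (e) follows from the second part of Lemma~\ref{lem-repr} and from Lemma~\ref{lem-hyp}.

For the converse, note that (e) implies (c), since a packing of balls has ply at most two. As $\ell^p$-treewidth is monotone under taking subgraphs, by Theorem~\ref{thm-dens}(b)
it suffices to show that the systems in (b), (c) and (d) give representations of bounded density of their intersection graphs.

In (b) and (c), let $r_v=\diam(S_v)$. A ball or a cube of diameter at least $s$ that meets $B(x,s)$ contains a ball or a cube of diameter $s$ lying in $B(x,2s)$,
and the density is bounded by comparing volumes. In (d), Ramsey's theorem bounds the number of sets of diameter at least $s$ meeting a ball of radius $s$ in terms of $k$ and $f(1)$.
We again let $r_v=\diam(S_v)$ when this is positive. We replace the empty sets by distinct points lying outside of all other sets, and we give all one-point sets a common value $r_v$,
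so small that a ball of this radius contains at most one of these points. Each point occurs as a one-point set fewer than $k$ times, and thus the density increases by at most $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-minor}]
By Lemma~\ref{lem-minor}, both classes satisfy condition (a) of Theorem~\ref{thm-main} with $p=2$. Hence, the first class satisfies (b), and the second one satisfies (e).
\end{proof}

\end{document}
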